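\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem*{mainproblem}{Main Problem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}
\title{Steady curved flames with a stagnation zone\\
in Landau's model with arbitrary gas expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every expansion ratio and every propagation speed above the normal
burning speed, we construct a steady curved flame in a two-dimensional
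channel as an exact solution of Landau's hydrodynamic model. The burnt gas
is rotational, and a contact discontinuity separates it from a stagnation
zone, as proposed by Zel'dovich, Istratov, Kidin and Librovich. We also
prove that a flame without such a zone is planar. In Euler--Lagrange
coordinates, the pressure and a corrected flow angle solve a single
elliptic system across the front, with a discontinuous nonsymmetric
coefficient matrix. An energy identity gives a modulus of continuity for
the pressure that is insensitive to the degeneracies of this system.
Together with Harnack's inequality, it allows a continuation argument
with no smallness assumption.
\end{abstract}

\section{Introduction}

Darrieus \cite{Darrieus} and Landau \cite{Landau} described a premixed
flame as a surface between two ideal incompressible fluids, advancing into
the denser one at a fixed normal speed. They found the plane front to be
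unstable at every wavelength. Flames in tubes can nevertheless travel
steadily, with a curved front and faster than a plane flame. Zel'dovich
\cite{Zeldovich} explained the saturation of the instability by corners of
the front. Zel'dovich, Istratov, Kidin and Librovich \cite{ZIKL} later
proposed, and computed approximately, a flow pattern for a steady flame in
a channel: the front meets the wall obliquely, the burnt gas leaves the
wall there, and a stagnation zone fills the gap. The existence of this
pattern is a free boundary problem with two unknown curves, in which the
front itself creates the vorticity behind it.

The analytical theory of curved flames rests mostly on reduced models.
Sivashinsky \cite{Sivashinsky} derived an equation for weak gas expansion,
and Thual, Frisch and H\'enon \cite{TFH} described its pole solutions.
Frankel \cite{Frankel} neglected the vorticity of the burnt gas. Tsien
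\cite{Tsien} treated long flames in ducts by a quasi-one-dimensional
approximation. Weakly nonlinear equations and numerical results are
reviewed in \cite{BL}. For arbitrary expansion, Kazakov \cite{Kazakov}
derived a closed equation for the traces of the flow on the front. These
works do not prove that the unreduced equations have a curved steady
solution, and we know of no such proof for any expansion ratio.

Our method comes from compressible flow. S.-X.~Chen \cite{ChenMach} used
the stream function as a coordinate to straighten a contact discontinuity
and obtained an elliptic system for the flow direction and the pressure.
Bae \cite{Bae} combined these coordinates with estimates for discontinuous
coefficients. The closest work is that of Chen, You and Zang \cite{CYZ} on
subsonic flow past a thin airfoil. Instead of matching two one-sided
solutions, they solve one equation in divergence form across the interface
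and recover the second unknown as a conjugate function. The transported
quantities are read from a pressure trace and enter only the coefficients.
We take this scheme from \cite{CYZ}.

In this paper, we apply it to a flame front, which the fluid crosses and
at which the flow angle jumps. The jump is a function of the pressure
alone, so it can be absorbed into a skew-symmetric part of the coefficient
matrix on one side. The resulting system degenerates at the tip of the
flame, where the skew part is unbounded, and at possible stagnation points
in the stream of burnt gas. Neither degeneracy affects the bound for the
Dirichlet integral of the pressure, and we derive the remaining estimates
from that bound. Two further ingredients are classical: mappings onto a
prescribed domain by solutions of elliptic systems \cite{Bojarski}, and
topological continuation for free streamline problems \cite{Leray,LS}.

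After stating the results, we pass to Euler--Lagrange coordinates in
Section~\ref{sec:reform}. Section~\ref{sec:linear} solves a linear problem
with measurable coefficients, and Section~\ref{sec:nonlinear} solves a
nonlinear problem regularized at the tip. The regularization is removed in
Section~\ref{sec:limit}. Section~\ref{sec:recovery} returns to the channel
and proves the two main theorems.

\subsection{Statement of the problem}

We work in the channel $\mathcal N=\R\times(0,1)$, in the frame of the
flame. The density of the fresh gas and the normal burning speed are both
taken to be one. The burnt gas has density $1/\sigma$, where $\sigma>1$ is
the expansion ratio. The front is an unknown graph
\[
\Sigma=\{(f(x_2),x_2):0<x_2<1\},\qquad f(0)=0,\quad f(1)=\ell,
\]
with tip $E_0=(0,0)$ and trailing edge $E_*=(\ell,1)$. A second unknown
graph starts at $E_*$:
\[
\Gamma=\{(x_1,\eta(x_1)):x_1>\ell\},\qquad \eta(\ell)=1,\quad 0<\eta\le1.
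\]
The fresh gas occupies $\Omega^-=\mathcal N\cap\{x_1<f(x_2)\}$. The
stagnation zone $\Omega^0=\{x_1>\ell,\ \eta(x_1)<x_2<1\}$ lies behind
$\Sigma$ and is empty if $\eta\equiv1$. The moving burnt gas occupies
$\Omega^+=\mathcal N\setminus\overline{\Omega^-\cup\Omega^0}$; see
Figure~\ref{fig}.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[font=\small]
\fill[gray!20] (6,2.4) .. controls (7,2.0) and (8.5,1.8) .. (11,1.8)
  -- (11,2.4) -- cycle;
\draw[thick] (0,0)--(11,0);
\draw[thick] (0,2.4)--(11,2.4);
\draw[very thick] (3.5,0) .. controls (3.5,1.1) and (4.6,1.9) .. (6,2.4);
\draw[thick,dashed] (6,2.4) .. controls (7,2.0) and (8.5,1.8) .. (11,1.8);
\draw[->,thick] (0.3,0.8)--(1.5,0.8) node[midway,above]{$U$};
\node at (2.5,1.6){$\Omega^-$};
\node at (6.8,0.8){$\Omega^+$};
\node at (10,2.12){$\Omega^0$};
\node at (4.45,1.15){$\Sigma$};
\node at (8.6,1.58){$\Gamma$};
\node[below] at (3.5,0){$E_0$};
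\node[above] at (6,2.4){$E_*$};
\end{tikzpicture}
\caption{The flame front, the contact discontinuity and the stagnation zone.}
\label{fig}
\end{figure}

The velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{euler}
\dv u=0,\qquad \rho\,(u\cdot\nabla)u+\nabla p=0\qquad\text{in }\Omega^\pm,
\end{equation}
with $\rho=1$ in $\Omega^-$ and $\rho=1/\sigma$ in $\Omega^+$. Let $n$ be
the unit normal to $\Sigma$ pointing into $\Omega^+$. Landau's burning law
and the conservation of mass and momentum give
\begin{equation}\label{front}
u^-\cdot n=1,\qquad u^+=u^-+(\sigma-1)n,\qquad p^+=p^--(\sigma-1)
\qquad\text{on }\Sigma.
\end{equation}
In $\Omega^0$ the gas is at rest, at an unknown constant pressure $p_0$.
The slip and contact conditions are
\begin{equation}\label{slip}
u^\pm\ \text{is tangent to the walls and to }\Gamma,\qquad
p^+=p_0\quad\text{on }\Gamma\cap\mathcal N.
\end{equation}
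The incoming stream is uniform, and its speed $U$ is the propagation speed
of the flame. Fixing the additive constant in the pressure, we require
\begin{equation}\label{inflow}
u\to(U,0)\ \text{uniformly as }x_1\to-\infty,\qquad
p+\tfrac12|u|^2=0\quad\text{in }\Omega^-.
\end{equation}

\begin{mainproblem}[Steady flame in a channel]
Given $\sigma>1$ and $U>0$, find $f\in C^1([0,1])$,
$\eta\in C^1([\ell,\infty))$, $p_0$ and $(u,p)$ such that:
\begin{enumerate}
\item $(u^\pm,p^\pm)$ is bounded and belongs to
$C(\overline{\Omega^\pm})\cap C^1(\Omega^\pm\cup\Sigma)$.
\item The conditions \eqref{euler}--\eqref{inflow} hold.
\item The moving gas flows downstream:
$\inf_{\Omega^-\cup\Omega^+}u_1>0$.
\end{enumerate}
\end{mainproblem}
\setcounter{problem}{1}

Conservation of mass in $\Omega^-$ gives
\begin{equation}\label{length}
U=\operatorname{length}\Sigma .
\end{equation}
Hence $U\ge1$, with equality only for the plane front $f\equiv0$.

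\subsection{The main results}

\begin{theorem}[Existence of curved flames]\label{thm:main}
For every $\sigma>1$ and every $U>1$, the Main Problem has a solution with
the following properties.
\begin{enumerate}
\item $f'(0)=0$ and $f'>0$ on $(0,1]$. The curve $\Sigma$ is smooth, and
$(u^\pm,p^\pm)\in C^\infty(\Omega^\pm\cup\Sigma)$.
\item $\eta'\le0$, $\eta'(\ell)<0$ and $\inf\eta>0$. In particular, the
stagnation zone extends from $E_*$ to infinity.
\item The flow in $\Omega^+$ is rotational, and $(u_2,p)\to(0,p_0)$
uniformly as $x_1\to+\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Necessity of the stagnation zone]\label{thm:rigid}
If a solution of the Main Problem has $\eta\equiv1$, then $U=1$ and
$f\equiv0$.
\end{theorem}

\begin{remark}
The set of steady speeds is therefore exactly $[1,\infty)$, so Landau's
steady equations do not select a speed. Reflection in the lower wall gives
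a symmetric flame with a $C^1$ front. Repeated reflection gives a periodic
cellular flame in the plane, with corners pointing into the burnt gas. We
make no claim about uniqueness or stability. At the walls and on $\Gamma$,
we assert only continuity of the flow.
\end{remark}

\section{Reformulation of the Main Problem}\label{sec:reform}

\subsection{The Euler--Lagrange transformation}

Consider a solution of the Main Problem. The equations are invariant under
dilations of $x$, so we may give the channel the width $1/U$. The total
mass flux is then one. Write
\[
u=q(\cos\theta,\sin\theta),\qquad n=(\cos\alpha,-\sin\alpha),\qquad
|\theta|,|\alpha|<\pi/2,
\]
and define the stream function by
$\nabla\psi=\rho(-u_2,u_1)$, $\psi(E_0)=0$. By \eqref{front}, $\psi$ is
the arclength on $\Sigma$. The abscissa of the front is therefore
$X(\psi)=\int_0^\psi\sin\alpha$. The coordinates
\[
y_1=x_1-X(\psi),\qquad y_2=\psi
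\]
map $\Omega^\pm$ onto the halves $D^\pm=D\cap\{\pm y_1>0\}$ of the strip
$D=\R\times(0,1)$. They send $E_0$ and $E_*$ to $e_0=(0,0)$ and
$e_*=(0,1)$.

We compactify the strip by adding its two ends,
$\K=\overline D\cup\{-\infty,+\infty\}$. Its boundary consists of three
closed arcs:
\[
\begin{gathered}
\gamma^-=(\partial D\cap\{y_1\le0\})\cup\{-\infty\},\\
\gamma^+=\{y_1\ge0,\ y_2=0\}\cup\{+\infty\},\qquad
\gamma^0=\{y_1\ge0,\ y_2=1\}\cup\{+\infty\}.
\end{gathered}
\]
They correspond to the walls of $\Omega^-$, the lower wall of $\Omega^+$,
and $\Gamma$.

In place of the pressure we use
\begin{equation}\label{r}
r=-2p-1\quad\text{in }\Omega^-,\qquad
r=-2p-1-2(\sigma-1)\quad\text{in }\Omega^+ .
\end{equation}
This function is continuous across $\Sigma$. Let
$\tau=u\cdot(\sin\alpha,\cos\alpha)$ be the tangential velocity on
$\Sigma$. Conditions \eqref{front} and \eqref{inflow} give, on $\Sigma$,
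\begin{equation}\label{trace}
r=\tau^2,\qquad (q^+)^2=\sigma^2+\tau^2,\qquad
\theta^-+\alpha=\arctan\tau,\qquad
\theta^++\alpha=\arctan(\tau/\sigma).
\end{equation}
Since $p+\rho q^2/2$ is constant along streamlines in each region,
$q^2=Q$, where
\begin{equation}\label{Q}
Q=1+r\quad\text{in }D^-,\qquad
Q=\sigma^2+\sigma r-(\sigma-1)\,r(0,y_2)\quad\text{in }D^+ .
\end{equation}
The last term carries the vorticity produced by the front. We shall
repeatedly use the implication
\begin{equation}\label{Qone}
r(y)\ge0,\quad r(0,y_2)-r(y)\le1\qquad\Longrightarrow\qquad Q(y)\ge1 .
\end{equation}

\subsection{Reduction to an elliptic problem}

Let $J$ be the rotation through $\pi/2$, and write $\nabla^\perp=J\nabla$.
Denote the derivatives in the directions $u/q$ and $Ju/q$ by
$\partial_\parallel$ and $\partial_\perp$. Given Bernoulli's law, the mass
equation and the normal component of the momentum equation read
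\begin{equation}\label{natural}
2\rho q^2\partial_\perp\theta=-\partial_\parallel r,\quad
2\rho q^2\partial_\parallel\theta=\partial_\perp r,
\qquad\text{that is,}\qquad
\nabla_x^\perp\theta=\frac{\nabla_xr}{2\rho q^2}.
\end{equation}
In the variables $(x_1,\psi)$,
\begin{equation}\label{operators}
\partial_\parallel=\cos\theta\,\partial_{x_1},\qquad
\partial_\perp=-\sin\theta\,\partial_{x_1}+\rho q\,\partial_\psi .
\end{equation}
Moreover, $\nabla_{(x_1,\psi)}=S\nabla_y$ with $S$ as below, and
$S^{\mathsf T}JS=J$. Thus \eqref{natural} becomes
\begin{equation}\label{system}
\nabla^\perp\theta=A\nabla r\qquad\text{in }D^\pm,
\end{equation}
where
\begin{equation}\label{A}
A=\frac1{2\rho q^2\cos\theta}\,S^{\mathsf T}
\begin{pmatrix}(\rho q)^{-1}&-\sin\theta\\-\sin\theta&\rho q\end{pmatrix}S,
\qquad
S=\begin{pmatrix}1&0\\-\sin\alpha(y_2)&1\end{pmatrix}.
\end{equation}
The next lemma reverses this reduction on either side. It does not use the
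conditions on the front.

\begin{lemma}\label{lem:inverse}
Let $r,\theta\in C(\overline{D^\pm})\cap H^1_{\rm loc}(D^\pm)$ and
$\alpha\in C([0,1])$ satisfy \eqref{system}, with $\sup|\theta|<\pi/2$ and
with $q^2=Q$ between two positive constants. Put $x_1=y_1+X(y_2)$. Then
there is $\varphi\in C^1(\overline{D^\pm})$ such that
\begin{equation}\label{phi}
d\varphi=\tan\theta\,dx_1+\frac{dy_2}{\rho q\cos\theta},\qquad
\varphi(e_0)=0 .
\end{equation}
The map $\Phi=(x_1,\varphi)$ is a local $C^1$ diffeomorphism, and in its
image $y_2$ is a stream function of $u=q(\cos\theta,\sin\theta)$. Wherever
$r,\theta,\alpha$ and $r(0,\cdot)$ are smooth, $u$ and the pressure
defined by \eqref{r} solve \eqref{euler}.
\end{lemma}

\begin{proof}
By \eqref{Q}, $\partial_{x_1}\log q=\partial_{x_1}r/(2\rho q^2)$ at fixed
$\psi$. With \eqref{operators}, the first equation in \eqref{natural}
becomes $\partial_{x_1}(\rho q\cos\theta)^{-1}=\partial_\psi\tan\theta$.
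No derivative of $r(0,\cdot)$ occurs here. The form in \eqref{phi} is thus
closed in the sense of distributions and has continuous coefficients, so
$\varphi$ exists. Solving \eqref{phi} for $dy_2$ gives
$dy_2=\rho(u_1\,d\varphi-u_2\,dx_1)$. Finally, \eqref{Q} and the second
equation in \eqref{natural} give the two components of the momentum
equation.
\end{proof}

We look for flames with $\tau\ge0$. By \eqref{trace}, the front then turns
the flow through the angle $\theta^--\theta^+=\delta(r)$, where
\[
\delta(r)=\arctan\sqrt r-\arctan(\sqrt r/\sigma).
\]
We have $\delta(0)=0$ and $0<\delta(r)\le\delta_*<\pi/2$ for $r>0$, with
$\delta_*$ depending on $\sigma$. Let $\iota$ be the indicator function of
$D^-$. We introduce a corrected angle $\Theta$, continuous across the
front, from which $\theta$ and $\alpha$ are recovered by
\begin{equation}\label{Theta}
\theta=\Theta+\iota\,\delta(r),\qquad
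\alpha(y_2)=\arctan\sqrt{r(0,y_2)}-\theta^-(0,y_2).
\end{equation}
On the set $\{r>0\}$, the two systems \eqref{system} merge into one:
\begin{equation}\label{merged}
\nabla^\perp\Theta=B\nabla r,\qquad B=A-\iota\,\delta'(r)J .
\end{equation}
The matrices $A$ and $B$ have the same quadratic form, but $\delta'(r)$
is of order $r^{-1/2}$ near $r=0$. We use the value $R$ of $r$ on the
contact discontinuity as a parameter, and identify $U$ afterwards.

\begin{problem}[Reformulated problem]\label{prob:ref}
Given $R>0$, find $r,\Theta\in C(\K)$ such that, with $Q,A,\theta,\alpha$
defined by \eqref{Q}, \eqref{A} and \eqref{Theta}:
\begin{enumerate}
\item $0\le r\le R$, $-\delta(r)\le\Theta\le0$ and $\inf Q>0$.
\item $r,\theta\in H^1_{\rm loc}(\overline{D^\pm})$, and \eqref{system}
holds with $q^2=Q$.
\item $\Theta=-\delta(r)$ on $\gamma^-$, $\Theta=0$ on $\gamma^+$, and
$r=R$ on $\gamma^0$.
\end{enumerate}
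\end{problem}

The last condition forces $r(e_0)=0$.

\begin{theorem}[Solvability of the reformulated problem]\label{thm:ref}
Let $0<R_0<1<R_1$. There is a compact connected set
$\mathcal C\subset[R_0,R_1]\times C(\K)^2$ of solutions $(R,r,\Theta)$ of
Problem~\ref{prob:ref} on which $R$ takes both values $R_0$ and $R_1$.
Each of these solutions has $r>0$ in $\overline D\setminus\{e_0\}$.
\end{theorem}

\section{The linear problem in a half-strip}\label{sec:linear}

The region $\{0<r<R,\ -\delta(r)<\Theta<0\}$ is a curvilinear triangle,
and the three boundary conditions in Problem~\ref{prob:ref} correspond to
its three sides. After regularization, we shall open the triangle at its
vertex $r=0$ into the half-strip $\Pi=(0,1)\times(0,\infty)$. We also use
$\Pi$ as the domain. The formula
\[
e^{\pi(y_1+iy_2)}=1-\frac2{\sin^2(\pi z/2)},\qquad z=z_1+iz_2,
\]
defines a conformal map of $D$ onto $\Pi$. It extends to a homeomorphism
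of $\K$ onto $\overline\Pi\cup\{\infty\}$, which sends $e_0$ to $\infty$
and the arcs $\gamma^+,\gamma^-,\gamma^0$ to the sides $z_1=0$, $z_1=1$
and the base $z_2=0$, respectively. We identify functions by this map. It
preserves Dirichlet integrals and conjugates the matrix of a system such
as \eqref{system} by a rotation.

Let $M$ be a measurable matrix on $\Pi$, not necessarily symmetric, with
\begin{equation}\label{elliptic}
M\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |M|\le\lambda^{-1}.
\end{equation}

\begin{problem}[Linear problem]\label{prob:lin}
Find $\chi,v\in H^1_{\rm loc}(\overline\Pi)$, with $\chi$ bounded, such
that
\[
\nabla^\perp\chi=M\nabla v\ \text{ in }\Pi,\qquad
\chi=z_1\ \text{ on the sides},\qquad v=0\ \text{ on the base}.
\]
\end{problem}

\begin{theorem}[Solvability of the linear problem]\label{thm:lin}
Problem~\ref{prob:lin} has a unique solution. It has the following
properties, with constants and a H\"older exponent depending only on
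$\lambda$.
\begin{enumerate}
\item[\rm(i)] $0\le\chi\le1$. On each unit square in $\overline\Pi$, the
Dirichlet integrals and H\"older seminorms of $\chi$ and $v$ are at most
$C$. The H\"older estimate for $\chi$ near a point uses \eqref{elliptic}
only in a neighbourhood of that point.
\item[\rm(ii)] If $w\in H^1(\Pi)$ has bounded support and constant trace
$w_0$ on the base, then
\begin{equation}\label{identity}
\int_\Pi M\nabla v\cdot\nabla w\,dz=-w_0 .
\end{equation}
\item[\rm(iii)] $\max\{0,cz_2-C\}\le v\le C(1+z_2)$.
\item[\rm(iv)] For $b>0$, the subsets $\{v<b\}$ and $\{v>b\}$ of
$\overline\Pi$ are connected.
\item[\rm(v)] If $M_k\to M$ almost everywhere, with the same $\lambda$,
then the solutions converge locally uniformly in $\overline\Pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1. Existence and local estimates.}
The system is equivalent to $J^{\mathsf T}\nabla v=N\nabla\chi$, where
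$N=J^{\mathsf T}M^{-1}J$ is bounded and uniformly elliptic. With
$P=\operatorname{diag}(1,-1)$, extend $N$ by $N(Pz)=PN(z)P$. If $(\chi,v)$
is a solution, extend $\chi$ evenly and $v$ oddly in $z_2$. Then $\chi$ is
a bounded weak solution of
\begin{equation}\label{scalar}
\dv(N\nabla\chi)=0\quad\text{in }(0,1)\times\R,\qquad
\chi=z_1\quad\text{on the boundary}.
\end{equation}
For the difference of two bounded solutions of \eqref{scalar},
Caccioppoli's inequality bounds the Dirichlet integral over $|z_2|<L$ by a
multiple of $1/L$. Hence there is at most one.

To construct it, solve the equation in $(0,1)\times(-L,L)$ with boundary
values $z_1$. The solutions lie in $[0,1]$. Caccioppoli's inequality and
the local De Giorgi--Nash estimates \cite[Theorems 8.24 and 8.29]{GT},
which do not require symmetry, let us pass to the limit $L\to\infty$ and
give (i) for $\chi$. By uniqueness, $\chi$ is even. The field
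$N\nabla\chi$ is divergence free, so it determines $v$ up to a constant,
and by symmetry we may choose $v$ odd. If $\beta$ is the H\"older exponent
of $\chi$, Caccioppoli's inequality bounds the Dirichlet integral of
$\chi$, and hence of $v$, by $C\varrho^{2\beta}$ on discs of radius
$\varrho\le1$. Morrey's lemma gives (i) for $v$. Property (v) follows from
these bounds, weak convergence of the gradients and uniqueness.

\step{Step 2. The integral identity.}
Approximate $\chi-z_1$ in $H^1_{\rm loc}(\overline\Pi)$ by smooth
functions $g$ vanishing near the sides. For these,
\[
\int_\Pi\nabla^\perp g\cdot\nabla w\,dz=-w_0\int_0^1g_{z_1}(z_1,0)\,dz_1=0 .
\]
The left side of \eqref{identity} therefore equals
$\int_\Pi w_{z_2}\,dz=-w_0$.

\step{Step 3. Growth and level sets.}
The upper bound in (iii) follows from (i). Let $\zeta(z_2)$ equal one for
$z_2\le L$, vanish for $z_2\ge L+1$, and be linear in between. Fix $z^*$
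with $z_2^*=L$. Taking $w=\zeta\,(v-v(z^*))$ in \eqref{identity} gives
\[
v(z^*)=\int_\Pi\zeta M\nabla v\cdot\nabla v\,dz
+\int_\Pi(v-v(z^*))M\nabla v\cdot\nabla\zeta\,dz .
\]
The second integral is bounded by (i). The first is at least
$c\int_{\{z_2<L\}}|\nabla\chi|^2\ge cL$, because $\chi$ passes from $0$ to
$1$ on each horizontal segment. Thus $v\ge cz_2-C$. The choice
$w=\min\{v,0\}$ is now admissible and gives $v\ge0$.

Suppose that $O$ is a component of $\{v<b\}$ that misses the base, or a
bounded component of $\{v>b\}$. Then $w=(v-b)\mathbf 1_O$ is admissible
with $w_0=0$. Identity \eqref{identity} gives $\nabla w=0$, so $w=0$,
which is false. Consequently, every component of $\{v<b\}$ contains the
base, and every component of $\{v>b\}$ contains $\{z_2>L\}$ for large $L$.
This proves (iv).
\end{proof}

\section{The regularized nonlinear problem}\label{sec:nonlinear}

Fix $0<R_0<1<R_1$ and a smooth nondecreasing function $\mu$ on
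$[0,\infty)$ with $\mu(t)=t$ for $t\le\frac12$ and $\mu(t)=1$ for
$t\ge1$. For $0<\varepsilon\le\frac12$, set
\[
\delta_\varepsilon(r)=\delta(r)\,\mu\bigl(\sqrt{r/\varepsilon}\bigr).
\]
Since $\delta$ is an odd analytic function of $\sqrt r$, we have
$\delta_\varepsilon\in C^1([0,\infty))$. Moreover,
\begin{equation}\label{deltaeps}
\delta_\varepsilon(0)=0,\qquad
0<\delta_{1/2}\le\delta_\varepsilon\le\delta\ \text{ on }(0,\infty),\qquad
\delta_\varepsilon=\delta\ \text{ on }[\varepsilon,\infty).
\end{equation}

\begin{problem}[Regularized problem]\label{prob:reg}
Solve Problem~\ref{prob:ref} with $\delta$ replaced by
$\delta_\varepsilon$, both in its statement and in \eqref{Theta}.
\end{problem}

We call a constant \emph{uniform} if it depends only on $\sigma$, $R_1$
and $\mu$. In this section and the next, $c$ and $C$ denote uniform
positive constants.

\subsection{The solution map}

Let $Y$ be the Banach space of continuous pairs $(\chi,v)$ on
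$\overline\Pi$ with finite norm $\sup e^{-z_2}(|\chi|+|v|)$. Fix
$\varepsilon$ and a truncation level $\kappa\in(0,1]$. Given
$R\in[R_0,R_1]$ and $(\chi,v)\in Y$, first project the values of $\chi$
onto $[0,1]$ and those of $v$ onto $[0,\infty)$. Then define $r\in(0,R]$
and $\Theta$ by
\begin{equation}\label{open}
v=\int_r^R\frac{dt}{\delta_\varepsilon(t)},\qquad
\Theta=-\delta_\varepsilon(r)\chi .
\end{equation}
This is possible because the integral diverges as $r\to0$. The regularized
form of \eqref{Theta} gives $\alpha$ and
$\theta=\delta_\varepsilon(r)(\iota-\chi)$, so $|\theta|\le\delta_*$. We
form $Q$ by \eqref{Q}, and $A$ by \eqref{A} with $q^2=\max\{Q,\kappa\}$.

The middle matrix in \eqref{A} is bounded below by
$(1-\sin\delta_*)\operatorname{diag}((\rho q)^{-1},\rho q)$, and
$q^2\le\sigma^2+\sigma R_1$. Hence
\begin{equation}\label{Abounds}
A\xi\cdot\xi\ge c|\xi|^2,\qquad |A|\le Cq^{-3}.
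\end{equation}
The lower bound does not deteriorate when $q$ is small. Put
\begin{equation}\label{M}
M=A+\delta_\varepsilon'(r)(\chi-\iota)J .
\end{equation}
After transfer to $\Pi$, this matrix satisfies \eqref{elliptic} with a
constant that depends on $\varepsilon$ and $\kappa$ but not on the input.
Let $\mathcal S(R,\chi,v)$ be the solution of Problem~\ref{prob:lin}. By
Theorem~\ref{thm:lin}(i), (iii) and (v), the map
$\mathcal S:[R_0,R_1]\times Y\to Y$ is continuous and has relatively
compact image.

Let $\mathcal F_{\varepsilon,\kappa}$ be the compact set of triples with
$\mathcal S(R,\chi,v)=(\chi,v)$. For such a triple the two projections
have no effect. Since $v\to\infty$ at $e_0$, the functions $r$ and
$\Theta$ extend continuously to $\K$ and vanish there. They satisfy the
boundary conditions of Problem~\ref{prob:reg}. In $D^\pm$ we have
$\nabla r=-\delta_\varepsilon\nabla v$, and therefore
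\[
\nabla^\perp\theta
=-\delta_\varepsilon\bigl(\nabla^\perp\chi
+\delta_\varepsilon'\,(\iota-\chi)J\nabla v\bigr)
=-\delta_\varepsilon A\nabla v=A\nabla r .
\]
In view of \eqref{energy} below, a fixed point with $\inf Q\ge\kappa$ thus
solves Problem~\ref{prob:reg}.

\subsection{Uniform estimates}

\begin{lemma}\label{lem:modulus}
Every fixed point satisfies
\begin{equation}\label{energy}
\int_D|\nabla r|^2\,dy\le C .
\end{equation}
The functions $r$ arising from all the sets
$\mathcal F_{\varepsilon,\kappa}$ form an equicontinuous family on $\K$.
\end{lemma}

\begin{proof}
\textbf{Step 1. The energy.}
Regard $r$ as a function of $v$ by \eqref{open}. In \eqref{identity} take
$w=G(v)$, where $G'=\delta_\varepsilon(r)^2$ on $[0,L]$ and $G=0$ on
$[L,\infty)$. The skew part of $M$ drops out. Letting $L\to\infty$, we
obtain
\[
\int_DA\nabla r\cdot\nabla r\,dy
=\int_0^\infty\delta_\varepsilon(r)^2\,dv
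=\int_0^R\delta_\varepsilon(r)\,dr\le\delta_*R_1 .
\]
Together with \eqref{Abounds}, this proves \eqref{energy}.

\step{Step 2. Points other than the tip.}
By Theorem~\ref{thm:lin}(iv), for $0<b<R$,
\begin{equation}\label{connected}
\{r>b\}\ \text{is connected and contains }\gamma^0,\qquad
\{r<b\}\ \text{is connected and contains }e_0 .
\end{equation}
Fix a point of $\K$. We use the coordinate $y$ if it is $e_0$, and $z$
otherwise. A small circle about this point meets the domain in a connected
arc, possibly the whole circle, and cuts off a cap. By \eqref{energy} and
the Cauchy--Schwarz inequality, for each small $\varrho$ there is a set of
radii in $(\varrho,\sqrt\varrho)$, of positive measure, whose arcs $I$
satisfy
\begin{equation}\label{CL}
\operatorname*{osc}_Ir\le\int_I|\nabla r|\,ds
\le\omega(\varrho):=C|\log\varrho|^{-1/2}.
\end{equation}
This is the Courant--Lebesgue lemma. A small cap does not contain all of
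$\gamma^0$, so \eqref{connected} gives $r\le\max_Ir$ in the cap. If the
centre is not $e_0$, the cap does not contain $e_0$, and likewise
$r\ge\min_Ir$ in it. This proves equicontinuity at every point except
$e_0$.

\step{Step 3. The tip.}
Let $I$ be a semicircle of radius $\varrho'$ about $e_0$ that satisfies
\eqref{CL}, with $\omega(\varrho)\le1$. We may choose it so that $\theta$
is absolutely continuous on each half of $I$ and \eqref{system} holds
almost everywhere on $I$. For $y\in I$, the point $(0,y_2)$ lies in the
closed cap, so $r(0,y_2)-r(y)\le1$. By \eqref{Qone} and \eqref{Abounds},
$|\nabla\theta|\le C|\nabla r|$ on $I$. Since $\theta$ vanishes at both
ends of $I$,
\[
\delta_{1/2}\bigl(r(0,\varrho')\bigr)
\le\delta_\varepsilon\bigl(r(0,\varrho')\bigr)
=(\theta^--\theta^+)(0,\varrho')\le C\omega(\varrho).
\]
The function $\delta_{1/2}$ is continuous and positive on $(0,R_1]$, so
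$r(0,\varrho')\to0$ uniformly as $\varrho\to0$. In the cap,
$0\le r\le r(0,\varrho')+\omega(\varrho)$. This completes the proof.
\end{proof}

For regularity at the front we use the following case of
\cite[Theorem 1.1]{LN}. Suppose that $B$ is uniformly elliptic, not
necessarily symmetric, and that $B$ and $g$ are H\"older continuous on each
half of a disc. Then an $H^1$ solution of $\dv(B\nabla w)=\dv g$ has a
H\"older continuous gradient on each closed half of any smaller concentric
disc. Its norm is controlled by $\|w\|_{L^2}$ and the piecewise norm of
$g$, with a constant depending on the discs and the bounds for $B$.

\begin{lemma}\label{lem:smooth}
Let $(r,\Theta)$ solve Problem~\ref{prob:ref} or Problem~\ref{prob:reg},
with $R\le R_1$. Suppose that $r\ge a$ and $Q\ge a$ in a disc of radius
$2d$ about $(0,b)$ contained in $D$, where $a>0$, and $a>\varepsilon$ in
the regularized case. Then $r$ and $\theta$ are smooth in
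$\overline{D^\pm}\cap\{|y_2-b|<d\}$. On each half of the concentric disc
of radius $d$, their derivatives of order $m$ are bounded in terms of
$m,a,d,\sigma,R_1$.
\end{lemma}

\begin{proof}
In the disc, $r$ and $\Theta$ are continuous and piecewise $H^1$, hence in
$H^1$. They satisfy \eqref{merged}, so $\dv(B\nabla r)=0$, with
ellipticity bounds depending only on $a,\sigma,R_1$. As in
Theorem~\ref{thm:lin}(i), $r$ and $\Theta$ have interior H\"older bounds.

On each side, $B$ is a smooth function of $r,\Theta$ and their values at
$(0,y_2)$. Thus a piecewise H\"older bound for the derivatives of
$(r,\Theta)$ up to order $m$ gives the same for $B$. We apply the quoted
estimate to $\partial_{y_2}^mr$, using difference quotients, and recover
the normal derivatives from the equation. This gives such a bound of order
$m+1$ for $r$ in a smaller disc, and then for $\Theta$ by \eqref{merged}.
Induction proves the estimates. In particular, $\alpha$ and $r(0,\cdot)$
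are smooth for $|y_2-b|<d$. The same induction, with interior Schauder
estimates for \eqref{system}, gives smoothness in the rest of the two
half-strips.
\end{proof}

For large $R$, formula \eqref{Q} does not by itself keep $Q$ positive.
This is the purpose of the next lemma.

\begin{lemma}\label{lem:speed}
There is a uniform $c_1\in(0,1]$ such that every element of
$\mathcal F_{\varepsilon,\kappa}$ with $\inf Q\ge\kappa$ satisfies
$\inf Q\ge c_1$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Location of the slow points.}
By Lemma~\ref{lem:modulus} and the compactness of $\K$, there is a uniform
$d>0$ such that $|r(y)-r(y')|\le\frac14$ whenever $|y-y'|\le2d$. Call
$y\in\overline D$ \emph{slow} if $Q(y)<1$. By \eqref{Qone}, a slow point
lies on the burnt side and satisfies $r(0,y_2)>r(y)+1$. Since $r(e_0)=0$
and $r=R=\max r$ on $\gamma^0$, it follows that
\[
y_1>2d,\qquad 2d<y_2<1-2d,\qquad r(0,y_2)>1 .
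\]
The disc of radius $2d$ about $(0,y_2)$ therefore lies in $D$ and contains
no slow point. In it, $r\ge\frac34>\varepsilon$. Writing
$r_\Sigma=r(0,\cdot)$, we obtain from Lemma~\ref{lem:smooth}
\begin{equation}\label{second}
|r_\Sigma''|\le C\qquad\text{on }(y_2-d,y_2+d).
\end{equation}

\step{Step 2. Physical coordinates for the burnt gas.}
Let $\Phi$ be the map of Lemma~\ref{lem:inverse} on $D^+$. Since
$0\le\theta^-\le\delta(r)\le\arctan\sqrt r$, we have $0\le\alpha<\pi/2$,
and $X$ is nondecreasing. Each level set of $x_1$ in $D^+$ is thus a
connected curve starting on $\gamma^+$. Along it, $\varphi$ increases
strictly from zero. Hence $\Phi$ is injective.

On the front $q\ge\sigma$, so \eqref{phi} gives $\varphi(0,y_2)\le C$.
Since $\varphi_{y_1}=\tan\theta\le0$ in $D^+$, we obtain
\begin{equation}\label{height}
0\le\varphi\le C\qquad\text{in }D^+ .
\end{equation}
Furthermore, $|\nabla_xy_2|=\rho q$ and $y_1=x_1-X(y_2)$, so
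$|D\Phi^{-1}|\le C$. There is consequently a uniform $d'>0$ such that, for
every slow $y$, the image of the disc of radius $d$ about $y$ contains the
disc of radius $d'$ about $\Phi(y)$.

\step{Step 3. Harnack's inequality.}
In the latter disc we have a smooth Euler flow. By \eqref{r} and
\eqref{Q}, its Bernoulli function is
\[
H(\psi)=p+\tfrac12\rho q^2
=\text{const}-\frac{\sigma-1}{2\sigma}\,r_\Sigma(\psi).
\]
The Euler equations give $\Delta\psi=\rho H'(\psi)$. Differentiating in
$x_2$, we find
\[
\Delta u_1+\frac{\sigma-1}{2\sigma^2}\,r_\Sigma''(\psi)\,u_1=0 .
\]
Here $u_1>0$, and the coefficient is uniformly bounded by \eqref{second}.
Harnack's inequality \cite[Corollary 8.21]{GT} gives
\[
u_1(x)\ge c\,u_1\bigl(x_1,x_2-\tfrac12d'\bigr)
\qquad\text{whenever }\Phi^{-1}(x)\text{ is slow}.
\]
Starting from a slow point, we repeat this downward step until we reach a
point that is not slow. By \eqref{height}, the number of steps is
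uniformly bounded. At the last point $u_1\ge\cos\delta_*$. Thus
$Q\ge u_1^2\ge c$ at every slow point.
\end{proof}

\subsection{Existence}

We use the continuation theorem of Leray and Schauder \cite{LS}; see also
\cite{Browder}. If $Y$ is a Banach space and
$\mathcal S:[R_0,R_1]\times Y\to Y$ is continuous with relatively compact
image, then the set of its fixed points has a connected component that
meets both $\{R_0\}\times Y$ and $\{R_1\}\times Y$.

\begin{proposition}\label{prop:reg}
For each $\varepsilon\in(0,\frac12]$, there is a compact connected set
$\mathcal C_\varepsilon\subset[R_0,R_1]\times C(\K)^2$ of solutions of
Problem~\ref{prob:reg} on which $R$ takes both values $R_0$ and $R_1$.
These solutions arise from fixed points and satisfy $Q\ge c_1$.
\end{proposition}

\begin{proof}
Take $\kappa=c_1/2$, and consider the component of
$\mathcal F_{\varepsilon,\kappa}$ given by the continuation theorem. By
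Lemma~\ref{lem:modulus} and the bound $|\Theta|\le\delta(r)$, the map
$(R,\chi,v)\mapsto(R,r,\Theta)$ is continuous from this component into
$\R\times C(\K)^2$. Hence $\inf Q$ is a continuous function on the
component. It omits the interval $[c_1/2,c_1)$ by Lemma~\ref{lem:speed}.
At $R=R_0<1$ it is at least one, by \eqref{Qone}. It is therefore at least
$c_1$ throughout, and the truncation has no effect. We take
$\mathcal C_\varepsilon$ to be the image of the component.
\end{proof}

\section{Proof of Theorem~\ref{thm:ref}}\label{sec:limit}

\begin{proof}
\textbf{Step 1. Passage to the limit.}
Let $\varepsilon_k\to0$ and
$(R^k,r_k,\Theta_k)\in\mathcal C_{\varepsilon_k}$. By
Lemma~\ref{lem:modulus}, along a subsequence $R^k\to R$ and $r_k\to r$
uniformly on $\K$.

Near a point where $r>0$, we have $\delta_{\varepsilon_k}'(r_k)=
\delta'(r_k)$ for large $k$, and these functions are bounded there. Since
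$Q_k\ge c_1$, the matrices \eqref{M} satisfy \eqref{elliptic} near that
point with a constant independent of $k$. By Theorem~\ref{thm:lin}(i), the
sequence $\Theta_k=-\delta_{\varepsilon_k}(r_k)\chi_k$ is equicontinuous
at the point. At a point where $r=0$, the same follows from
$|\Theta_k|\le\delta(r_k)$. After a further extraction,
$\Theta_k\to\Theta$ uniformly on $\K$.

Since $\delta_{\varepsilon_k}\to\delta$ uniformly, the quantities
$\theta_k,\alpha_k,Q_k,A_k$ converge uniformly to those determined by
$(r,\Theta)$, and $Q\ge c_1$. By \eqref{energy}, \eqref{Abounds} and
\eqref{system}, $\nabla r_k$ and $\nabla\theta_k$ are bounded in
$L^2(D^\pm)$. Equation \eqref{system} passes to the weak limit. Thus
$(R,r,\Theta)$ solves Problem~\ref{prob:ref}.

\step{Step 2. The zero set of $r$.}
Let $Z=\{r=0\}\subset\K$. For small $b>0$ and large $k$,
\[
Z\subset\{r_k<b\}\subset\{r\le2b\}.
\]
By \eqref{connected}, $Z$ lies in the component of $\{r\le2b\}$ that
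contains $e_0$. These components are compact and decrease to $Z$ as
$b\to0$. Hence $Z$ is connected.

In each of $D^\pm$, the function $r\ge0$ solves the uniformly elliptic
equation $\dv(A\nabla r)=0$. It is not constant, since $r(e_0)=0$ and
$r(e_*)=R$. The strong maximum principle \cite[Theorem 8.19]{GT} gives
$r>0$ in $D^\pm$. Consider an open segment of $\partial D^\pm$ on which
$\theta^\pm=0$. By \eqref{system}, the conormal derivative of $r$ vanishes
there in the weak sense. After even reflection, the same principle gives
$r>0$ on the segment.

This applies to the three walls, while $r=R$ on $\gamma^0$. The connected
set $Z$ is therefore of the form $\{0\}\times[0,b_0]$. On $Z$ we have
$\theta^-=0$, because $0\le\theta^-\le\delta(r)$. If $b_0>0$, the
reflection argument would give $r>0$ on $\{0\}\times(0,b_0)$, which is
false. Hence $Z=\{e_0\}$.

\step{Step 3. The connected family.}
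By Step~1, the union of the compact sets $\mathcal C_{\varepsilon_k}$ is
relatively compact in $\R\times C(\K)^2$. A subsequence of these sets
converges in the Hausdorff distance to a compact set $\mathcal C$, which is
connected because they are. On $\mathcal C$, the parameter takes the
values $R_0$ and $R_1$. Steps~1 and~2 apply to each of its elements.
\end{proof}

\section{Recovery of the flow and proofs of Theorems~\ref{thm:main}
and~\ref{thm:rigid}}\label{sec:recovery}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that each $(R,r,\Theta)\in\mathcal C$ gives a flame of speed
\begin{equation}\label{U}
\mathcal U=\sqrt{1+r(-\infty)} .
\end{equation}

\step{Step 1. The front.}
Since $r>0$ on the open front, Lemma~\ref{lem:smooth} shows that $r$ and
$\theta$ are smooth in $\overline{D^\pm}\cap\{0<y_2<1\}$.
Lemma~\ref{lem:inverse} provides a function $\varphi^\pm$ and an Euler
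flow on each side. On $y_1=0$, formulas \eqref{Q} and \eqref{Theta} give
\eqref{trace} with $\tau=\sqrt r$. Hence, on both sides,
\begin{equation}\label{match}
\rho q\cos(\theta+\alpha)=1,\qquad q\sin(\theta+\alpha)=\sqrt r .
\end{equation}
By \eqref{phi} and the first of these identities,
\[
\frac{d}{dy_2}\varphi^\pm(0,y_2)
=\tan\theta\sin\alpha+\frac{\cos(\theta+\alpha)}{\cos\theta}=\cos\alpha .
\]
The functions $\varphi^\pm$ therefore agree on the front and define one
Lipschitz map $\Phi$ on $\overline D$. The image of the front has unit
tangent $(\sin\alpha,\cos\alpha)$. Identities \eqref{match} and \eqref{r}
are then exactly the conditions \eqref{front}.

The bounds $0\le\theta^-\le\delta(r)$ give
\[
\sqrt r/\sigma\le\tan\alpha\le\sqrt r .
\]
Thus the front is a $C^1$ graph $x_1=f(x_2)$, smooth away from its ends,
with $f'=\tan\alpha$. This slope vanishes at the tip and is positive
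elsewhere.

\step{Step 2. The channel and the stagnation zone.}
At fixed $x_1$, the derivative $\varphi_\psi=(\rho q\cos\theta)^{-1}$ lies
between two positive constants. Hence $\Phi$ is a bi-Lipschitz map onto
the region between the images of $y_2=0$ and $y_2=1$, and the vertical
distance between these images is bounded below.

On $y_2=0$ we have $\theta=0$, so $\varphi=0$. On $y_2=1$, $y_1\le0$, we
also have $\theta=0$, so $\varphi$ is a constant $h$. Continuity at
$-\infty$ gives $u\to(\mathcal U,0)$, and therefore $h=1/\mathcal U$.
The image of the remaining half-line is a $C^1$ graph $x_2=\eta(x_1)$ with
$\eta'=\tan\theta\le0$. At $e_*$ we have $\theta^-=0$ and $r=R$, so
\[
\eta'(\ell)=-\tan\delta(R)<0 .
\]
Along this graph, the pressure equals
\[
p_0=-\tfrac12(1+R)-(\sigma-1).
\]
We fill the region between the graph and the line $x_2=h$ with gas at rest
at pressure $p_0$, and dilate the channel to width one. The result solves
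the Main Problem with speed $\mathcal U$. Continuity at $+\infty$ gives
$(u_2,p)\to(0,p_0)$. The Bernoulli function of the burnt gas is not
constant, since $r(e_0)\ne r(e_*)$, so this gas is rotational. All three
properties in the theorem hold.

\step{Step 3. The range of speeds.}
By \eqref{euler}--\eqref{slip}, the momentum flux
$\int_0^1(\rho u_1^2+p)\,dx_2$ has the same value on sections ahead of the
front and behind it. Upstream it tends to $\mathcal U^2/2$. Downstream,
$p\to p_0$, the mass flux is $\mathcal U$, and
$u_1^2\le\sigma^2+\sigma R$. Consequently,
\[
\tfrac12\mathcal U^2\le p_0+\mathcal U\sqrt{\sigma^2+\sigma R}.
\]
Combining this with $p_0\le-R/2$ and \eqref{U}, we obtain
\begin{equation}\label{range}
\frac{R}{2\sqrt{\sigma^2+\sigma R}}\le\mathcal U\le\sqrt{1+R}.
\end{equation}
Now let $U>1$ be given. Choose $R_0\in(0,1)$ so that the upper bound in
\eqref{range} is less than $U$ at $R=R_0$. Choose $R_1>1$ so that the
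lower bound exceeds $U$ at $R=R_1$. The function \eqref{U} is continuous
on the connected set $\mathcal C$ of Theorem~\ref{thm:ref}, so it takes
the value $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We work in the physical channel. Relations \eqref{r}, \eqref{trace} and
\eqref{natural} hold whatever the sign of $\tau$. On $\Sigma$,
\[
r=\tau^2,\qquad
\theta^--\theta^+=g(\tau):=\arctan\tau-\arctan(\tau/\sigma).
\]
Since $\eta\equiv1$, both $\theta^-$ and $\theta^+$ vanish on the walls.
Hence $\tau=0$ at $E_0$ and at $E_*$.

By \eqref{natural}, $\dv(\rho q^2\nabla\theta)=0$ in $\Omega^\pm$, and
$\rho q^2$ lies between two positive constants. Apply Caccioppoli's
inequality to $(\pm\theta-t)_+$ and let $t\downarrow0$. This shows that
$\nabla\theta$, and hence $\nabla r$, is locally square integrable up to
the walls, away from $E_0$ and $E_*$.

Fix $b>0$ and put $w=(r-b)_+$. This function is bounded and continuous on
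$\overline{\mathcal N}$ and vanishes near $E_0$ and $E_*$. Let
$\zeta(x_1)$ be a cutoff equal to one on $[-L,L]$ and supported in
$[-2L,2L]$, with $|\zeta'|\le1/L$ and $L>\max|f|$. We integrate by parts
in $\Omega^-$ and $\Omega^+$. The walls contribute nothing because
$\theta=0$ there. Orienting $\Sigma$ from $E_0$ to $E_*$, we obtain
\[
\int_{\mathcal N}\frac{\nabla r\cdot\nabla(\zeta^2w)}{2\rho q^2}\,dx
=\sum_\pm\int_{\Omega^\pm}\nabla^\perp\theta\cdot\nabla(\zeta^2w)\,dx
=-\int_\Sigma(\tau^2-b)_+\,g'(\tau)\,d\tau=0 .
\]
The last equality holds because $\tau$ vanishes at both ends of $\Sigma$.
It follows that
\[
\int_{\mathcal N}\zeta^2|\nabla w|^2\,dx
\le C\int_{\mathcal N}w^2|\zeta'|^2\,dx\le\frac CL,
\]
with $C$ independent of $L$. Thus $w$ is constant, and so $w=0$. Since $b$
is arbitrary, $r\le0$. Letting $x_1\to-\infty$ gives $U^2-1\le0$. By
\eqref{length}, $U=1$ and $f\equiv0$.
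\end{proof}

\end{document}
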